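# The profile maximum likelihood estimator in current status linear regression with many covariates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limit distribution of the profile maximum likelihood estimator (MLE) in the current status linear regression model, known in econometrics as Cosslett's estimator, when the design is Gaussian and the number $d$ of covariates lies between $n^{1/3+\eta}$ and $n^{1-\eta}$. Every linear contrast of the estimator is $\sqrt n$-consistent and asymptotically normal, but not efficient. Its asymptotic variance is $\kappa\approx2.539$ times the information bound. The constant $\kappa$ is given explicitly by a theta function and does not depend on the error distribution, the covariance of the design or the growth rate of $d$. We also show that the likelihood ratio statistic is approximately $5.078\,d$, and that the error of the estimated distribution function has the autocovariance of a regular staircase with explicit step width. The proof combines a new extremal property of the staircase among monotone functions with the ground state formula for spherical spin glasses.

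## 1. Introduction

A regression model often has to be fitted to a response that is never seen. In the current status model, all that is recorded about $Y$ is on which side of an inspection time $T$ it falls. We study the linear model $Y=\beta_0'X+\varepsilon$, where $\varepsilon$ is independent of $(T,X)$ and has an unknown distribution function $F_0$. This is also the binary choice model of econometrics, with the coefficient of $T$ normalized to one.

The natural estimator maximizes the likelihood over $\beta$ and all distribution functions. Cosslett [9] proved its consistency in 1983. An upper bound of order $n^{-1/3}$ on its error was obtained in [20], and in [1] for the related least squares estimator in the monotone single index model. Groeneboom and Hendrickx [14] constructed $\sqrt n$-consistent estimators from score equations; see also [2, 3], and [17, 20] for efficient estimators based on smoothing. For the profile MLE itself they conjectured, after simulations with one covariate, that it is $\sqrt n$-consistent but not efficient. None of these papers finds its limit distribution.

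For a growing number of covariates, there are results on rank estimators [12], the maximum score estimator [19] and iterative or multi-step procedures [11, 16, 21]. We know of no distribution theory for the profile MLE in this setting. With a known logistic link, the MLE departs from classical theory when $d$ is proportional to $n$ [22]. Spin glass methods have been applied to nonconvex estimators in that same proportional regime [18].

We prove that, for Gaussian designs and $n^{1/3+\eta}\le d\le n^{1-\eta}$, the profile MLE is $\sqrt n$-consistent and inefficient, and we compute the loss exactly. Its efficiency is about $39\%$ for every error distribution that we allow, although $d/n\to0$. The conjecture in [14] was made for fixed $d$, which we do not treat.

The loss arises as follows. Replacing $F_0$ by a staircase lowers the expected log likelihood. It also makes the log likelihood a rough function of $\beta$, and a rough function of many variables has a high maximum. When the steps have width of order $\sqrt{d/n}$, both effects are of order $d$, and the second can be the larger. The main difficulty is to find which of all monotone functions gains most from this exchange.

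Section 2 describes the model. Section 3 contains the results and a road map of their proof. The constants are evaluated in Section 4, and Section 5 is a discussion. The proofs are in the Appendix.

## 2. Model description

We observe $n$ independent copies of $(T,X,\Delta)$, where $X\in\mathbb R^d$ and $\Delta=1\{\beta_0'X+\varepsilon\le T\}$. The log likelihood is
$$
l_n(\beta,F)=\sum_{i=1}^n\bigl[\Delta_i\log F(T_i-\beta'X_i)+(1-\Delta_i)\log\{1-F(T_i-\beta'X_i)\}\bigr].
$$
The MLE $(\hat\beta_n,\hat F_n)$ maximizes $l_n$ over $\beta\in\mathbb R^d$ and all distribution functions $F$, without truncation or a compactness constraint. The dimension, $\beta_0$ and the law of $(T,X)$ may depend on $n$. We assume the following.

- **(A1)** $n^{1/3+\eta}\le d\le n^{1-\eta}$ for some fixed $\eta>0$.
- **(A2)** The vector $(T,X)$ is centered and Gaussian with nonsingular covariance. The index $U=T-\beta_0'X$ has variance one, and $\operatorname{Var}(T\mid X)$ is bounded away from zero.
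- **(A3)** $F_0$ is fixed and $0<F_0<1$. The function $\Lambda_0=\log\{F_0/(1-F_0)\}$ is twice continuously differentiable, and $|\Lambda_0'(u)|+|\Lambda_0''(u)|\le C_0e^{C_0|u|}$ for some $C_0$.

Condition (A3) covers normal, logistic, Student and extreme value errors of any location and scale.

Let $\phi$ be the standard normal density and $f_0=F_0'$. By (A2),
$$
X=aU-\Sigma^{1/2}Z,\qquad \Sigma=\operatorname{Cov}(X\mid U),
$$
where $Z\sim N(0,I_d)$ is independent of $(U,\Delta)$. Since $\operatorname{Var}(T\mid X)=1/(1+a'\Sigma^{-1}a)$, the quantity $a'\Sigma^{-1}a$ is bounded. Put $\xi=\Delta-F_0(U)$. The efficient score [10, 14, 20] is $\Sigma^{1/2}Z\Lambda_0'(U)\xi$, and the efficient information is
$$
\mathcal I=J\Sigma,\qquad J=\int\frac{f_0^2}{F_0(1-F_0)}\,\phi\in(0,\infty).
$$
We write
$$
\sigma=\sqrt{\frac d{nJ}},\qquad S=\sum_{i=1}^n\xi_i\Lambda_0'(U_i)Z_i,\qquad \tilde\beta_n=\beta_0+\frac{\Sigma^{-1/2}S}{nJ}.
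$$
Thus $\tilde\beta_n$ is the linear expansion of an efficient estimator.

The profile likelihood depends only on the ordering of the $T_i-\beta'X_i$, and breaking a tie cannot lower it. Its maximizers therefore form a nonempty open set. We choose among them by a rule that does not depend on the coordinates. Let $\hat\Omega$ be the sample second moment matrix of $(T,X)$. Draw a vector from $N(0,\hat\Omega^{-1})$, conditioned on being a positive multiple of $(1,-\beta')'$ for a maximizer $\beta$, and let $\hat\beta_n$ be that maximizer. Let $\hat F_n$ be any maximizer of $l_n(\hat\beta_n,\cdot)$.

## 3. Behavior of the profile MLE

Define
$$
\vartheta(q)=\sum_{k\in\mathbb Z}e^{-2\pi^2k^2q},\qquad c(q)=-\tfrac12\vartheta'(q).
$$
Let $q_*$ be the positive solution of
$$
\int_0^q\sqrt{c(p)}\,dp=\bigl(q+\tfrac16\bigr)\sqrt{c(q)},\tag{3.1}
$$
which exists and is unique by Lemma 6.3. Our constants are
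$$
\kappa=\vartheta(q_*)-q_*\vartheta'(q_*)\approx2.539,\qquad w_*=2\sqrt{c(q_*)}\approx5.519.\tag{3.2}
$$

### 3.1. The regression parameter

**Theorem 3.1.** *Let (A1)–(A3) hold.*

*(i) [Exact error]*
$$
\frac nd\,(\hat\beta_n-\beta_0)'\,\mathcal I\,(\hat\beta_n-\beta_0)\xrightarrow{p}\kappa .
$$

*(ii) [Asymptotic normality] For every sequence of nonzero vectors $v_n\in\mathbb R^d$,*
$$
\sqrt{\frac n{v_n'\mathcal I^{-1}v_n}}\begin{pmatrix}v_n'(\tilde\beta_n-\beta_0)\\ v_n'(\hat\beta_n-\tilde\beta_n)\end{pmatrix}\xrightarrow{\mathcal D}N\left(0,\begin{pmatrix}1&0\\0&\kappa-1\end{pmatrix}\right).
$$
*In particular, $\sqrt n\,v_n'(\hat\beta_n-\beta_0)/(v_n'\mathcal I^{-1}v_n)^{1/2}\xrightarrow{\mathcal D}N(0,\kappa)$.*

So the MLE behaves as an efficient estimator plus independent noise, and the noise is the larger part.

**Remark 3.1.** The loss is due to the method, since much simpler estimators can do better. Regress $\Delta$ linearly on $(1,T,X)$ and normalize the coefficient of $T$. Conditioning on the $(U_i,\Delta_i)$, Gaussian regression theory gives the limit in (i) as $J\{\operatorname{Var}(\Delta)-\gamma^2\}/\gamma^2$, where $\gamma=Ef_0(U)$. For standard logistic errors this is about $1.003$.

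### 3.2. The likelihood ratio and the distribution function

For large $n$, define the interval $B=[u_-,u_+]$ by $u_-<0<u_+$ and
$$
\phi(u_-)F_0(u_-)=\phi(u_+)\{1-F_0(u_+)\}=\sigma^{3/2}.
$$
Its endpoints tend to $\pm\infty$. The standardized error of $\hat F_n$ on $B$ is
$$
r_n=(\hat F_n-F_0)\Bigl\{\frac{\phi}{F_0(1-F_0)}\Bigr\}^{1/2}1_B .
$$

**Theorem 3.2.** *Let (A1)–(A3) hold.*

*(i) [Likelihood ratio]*
$$
\frac2d\Bigl\{\max_{\beta,F}l_n(\beta,F)-\max_Fl_n(\beta_0,F)\Bigr\}\xrightarrow{p}\kappa+\frac{w_*^2}{12}.
$$

*(ii) [Staircase structure] For every real $x$, with fractional part $\bar x$,*
$$
\frac nd\int r_n(u)\,r_n(u+xw_*\sigma)\,du\xrightarrow{p}w_*^2\Bigl\{\frac1{12}-\frac{\bar x(1-\bar x)}2\Bigr\}.
$$

The expression in braces is the autocovariance of the error made in rounding to the nearest integer. Hence $r_n$ is asymptotically periodic with period $w_*\sigma$, as it would be if $\hat F_n$ were $F_0$ evaluated at a rounded argument. This period is of larger order than the usual step width $n^{-1/3}$ of an isotonic estimator.

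**Remark 3.2.** Theorem 3.1(i) holds uniformly over all maximizers. The selection rule of Section 2 is used only for the second parts of the two theorems.

### 3.3. Road map of the proof

By (A1), the relevant monotone functions have entropy $o(d)$, so they can be treated one at a time. For a fixed function, the maximum of the log likelihood over $\beta$ can be compared with the maximum of an isotropic Gaussian field minus a quadratic form.

Section 6.1 shows that, at a given distance from $F_0$, a regular staircase maximizes the increments of this field at all scales simultaneously. The Sudakov–Fernique principle then reduces the problem to staircases. For a staircase the field is a spherical spin glass, and Section 6.2 solves the resulting variational problem explicitly.

Section 6.3 transfers the solution to the likelihood, with three perturbation parameters added. Section 6.4 locates the MLE by differentiating the limiting maximum in these parameters.

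## 4. Computation of the constants

With $z=1/(2q)$, Poisson summation gives
$$
\vartheta(q)=\frac{\sum_{j\in\mathbb Z}e^{-j^2z}}{\sqrt{2\pi q}},\qquad c(q)=\frac{\Theta(z)}{\sqrt{32\pi q^3}},\qquad\Theta(z)=\sum_{j\in\mathbb Z}(1-2j^2z)e^{-j^2z}.\tag{4.1}
$$
If only the term $j=0$ is kept, (3.1) becomes $4q=q+1/6$, so that $z=9$. The omitted terms contain the factor $e^{-z}$ and change little. Including them gives $z\approx9.024$ and the following values.

| Quantity | Term $j=0$ only | Value |
|---|---|---|
| $q_*$ | $1/18$ | $0.0554$ |
| $\kappa$ | $9/(2\sqrt\pi)$ | $2.539$ |
| $w_*^2$ | $54/\sqrt\pi$ | $30.46$ |
| $\kappa+w_*^2/12$ | $9/\sqrt\pi$ | $5.078$ |

The efficiency of the MLE is $1/\kappa\approx0.394$. A nominal $95\%$ interval centered at the MLE and based on the efficient information has limiting coverage of about $78\%$. These decimal values are not used in the proofs.

## 5. Discussion

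Monotonicity alone gives the MLE the parametric rate in the range (A1), but it does not give efficiency. Asymptotically, the MLE is only as accurate as an efficient estimator that uses $39\%$ of the sample. The likelihood ratio test with $\chi^2_d$ critical values rejects the true $\beta_0$ with probability tending to one.

The Gaussian design is used for isotropy and rotational invariance, and we have not proved that other designs give the same constant. The exponent $1/3$ in (A1) marks the point where $\sigma$ reaches the ordinary step width $n^{-1/3}$. Below it the entropy of the monotone functions is no longer negligible, and our results should not be extrapolated to that range or to fixed $d$.

## 6. Appendix

The symbol $\|\cdot\|$ denotes the Euclidean norm or the norm of $L_2(\mathbb R)$, and $N$ is a standard normal variable. We abbreviate "with probability tending to one" to "w.h.p.". Put
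$$
D(q)=\sum_{k\ge1}\frac{1-e^{-2\pi^2k^2q}}{2\pi^2k^2}.
$$
Then $1+2D'=\vartheta$, $D''=-c$, $D(\infty)=1/12$ and $D(q)\le\sqrt q/2$.

### 6.1. An extremal property of the regular staircase

For $s\in L_2(\mathbb R)$, let $D_s(q)=\frac12E\|s(\cdot+\sqrt qN)-s\|^2$. The function $D$ is the corresponding quantity, per unit length, for the rounding error.

**Lemma 6.1.** *Let $s\ne0$ have bounded variation and let $\rho$ be Lipschitz, both with compact support. Suppose that the measure $ds+\rho\,du$ is nonnegative. Take $\Gamma\ge\|\rho\|^2+2\|\rho'\|\,\|s\|$, and define $w>0$ and $\delta$ by*
$$
\|s\|^2=\frac{\Gamma w^2}{12},\qquad\delta=\sup_q\Bigl|D(q)-\frac{D_s(w^2q)}{\Gamma w^2}\Bigr|.
$$
*Then $D_s(q)\le\Gamma w^2D(q/w^2)$ for all $q\ge0$. More precisely, there is an absolute constant $c_1\in(0,1]$ such that*
$$
\frac{D_s(q)}\Gamma\le(1-\epsilon)\,w^2D(q/w^2)+\frac{\epsilon q}{12}\qquad(q\ge0,\ \ 0\le\epsilon\le c_1\delta).\tag{6.1}
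$$

The proof uses Hermite interpolation of Gaussians at the integers, as in [4], and positive definiteness of partial products, an idea of Cohn and Kumar [8]. Their theorem concerns repulsive potentials. Here attraction and repulsion are both present, and we handle this with a monotone likelihood ratio argument.

*Proof.* Replacing $s(u)$ by $w^{-1/2}s(wu)$ and $\rho(u)$ by $w^{1/2}\rho(wu)$, we may assume $w=1$. For bounded even $f$, write
$$
\langle f\rangle=\iint f(u-v)\,ds(u)\,ds(v).
$$
If $f\ge0$ is integrable, we expand its double integral against $ds+\rho\,du$ and integrate by parts. This gives
$$
0\le\langle f\rangle-2\int(f*\rho')s+\int(f*\rho)\rho\le\langle f\rangle+\Gamma\int f.\tag{6.2}
$$

*Step 1: an expansion of the Gaussian.* Let $y_i=\lceil i/2\rceil^2$, and let $E_0,E_1,\dots$ be independent standard exponential variables. For $j\ge0$ and $z>0$, put
$$
R_j=\sum_{i>j}\frac{E_i}{y_i},\qquad P_j(r)=\prod_{i>j}\Bigl(1-\frac{r^2}{y_i}\Bigr),\qquad\psi_j(z,r)=E\bigl[e^{-r^2(z-R_j)};R_j\le z\bigr].
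$$
Let $\pi_0(z)=P(R_0\le z)$, and let $\pi_j(z)=P(R_j\le z<R_{j-1})$ for $j\ge1$.

Conditioning on $R_j$ and integrating over $E_j$ gives $\psi_j=\pi_j+(1-r^2/y_j)\psi_{j-1}$. Hence $P_j\psi_j=\pi_jP_j+P_{j-1}\psi_{j-1}$. Since $P_j\psi_j\to e^{-zr^2}$ as $j\to\infty$,
$$
e^{-zr^2}=\sum_{j\ge1}\pi_j(z)P_j(r)+P_0(r)\psi_0(z,r),\qquad P_0(r)=\Bigl(\frac{\sin\pi r}{\pi r}\Bigr)^2.\tag{6.3}
$$

By Cauchy's cosine integral, $A_k(r)=\prod_{i>k}(1-r^2/i^2)$ is the characteristic function of the density proportional to $\cos^{2k}(\omega/2)$ on $[-\pi,\pi]$. Thus $P_j=A_{\lfloor j/2\rfloor}A_{\lceil j/2\rceil}$ is positive definite and bounded by one. In particular $\langle P_j\rangle\ge0$.

Let $\mathcal Tf=\int f-\sum_{k\in\mathbb Z}f(k)$. Parseval's identities for Fourier integrals and series give $\mathcal TP_j=0$ and $\int A_k^2=\sum_iA_k(i)^2\le2k+1$. So $\int|P_j|+\sum_k|P_j(k)|=O(j)$. Also $\pi_j(z)\le z^{-3}ER_{j-1}^3=O(j^{-3})$. We may therefore apply both $\mathcal T$ and $\langle\cdot\rangle$ to (6.3) term by term.

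Write $f_z(r)=P_0(r)\psi_0(z,r)/\pi_0(z)$. This function equals one at zero and vanishes at the other integers. We obtain
$$
\frac{\langle e^{-zr^2}\rangle+\Gamma\,\mathcal Te^{-zr^2}}{\pi_0(z)}=\sum_{j\ge1}\frac{\pi_j(z)}{\pi_0(z)}\langle P_j\rangle+\Bigl\{\langle f_z\rangle+\Gamma\int f_z\Bigr\}-\Gamma.\tag{6.4}
$$

*Step 2: the right side of (6.4) is nonincreasing in $z$.* Each $R_j$ is a sum of independent exponential variables. It therefore has a log-concave density $h_j$, positive on $(0,\infty)$, and $\pi_0$ is log-concave. For $j\ge1$,
$$
\pi_j(z)=\frac{h_{j-1}(z)}{y_j},\qquad\pi_0(z)=\int_0^\infty h_{j-1}(z-t)\,P(R_0-R_{j-1}\le t)\,dt.
$$
Since $h_{j-1}(z-t)/h_{j-1}(z)$ is nondecreasing in $z$, the ratio $\pi_j/\pi_0$ is nonincreasing.

For $r\ne0$ we have $\psi_0(z,r)=\pi_0(z)-E\pi_0(z-E_0/r^2)$, so $f_z(r)$ is nonincreasing in $z$ as well. Applying (6.2) to $f_z-f_{z'}$ for $z<z'$ completes this step.

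*Step 3: conclusion.* Let $\phi_q$ be the $N(0,q)$ density. Plancherel's identity gives $\langle\phi_q\rangle=2D_s'(q)$, and (4.1) gives $\mathcal T\phi_q=-2D'(q)$. Define
$$
t(q)=\int_0^qp^{-1/2}\pi_0\bigl(1/(2p)\bigr)\,dp .
$$
Then $t(q)\asymp\sqrt q$ on $(0,1]$, and $t(\infty)<\infty$ because $\pi_0(z)\le z^2$. Step 2, with $z=1/(2q)$, says that $(D_s'-\Gamma D')/t'$ is nondecreasing in $q$.

Hence $D-D_s/\Gamma$ is a concave function of $t$. It vanishes at $q=0$ and at $q=\infty$, so it is nonnegative. Concavity also gives
$$
D(q)-\frac{D_s(q)}\Gamma\ge\delta\,\frac{\min\{t(q),t(\infty)-t(q)\}}{t(\infty)}\ge c_1\delta D(q)\qquad(q\le1).
$$
This proves (6.1) for $q\le1$. For $q>1$ it follows from $D_s/\Gamma\le D\le q/12$. ∎

### 6.2. The Gaussian limit problem

Let $H$ be the continuous stationary centered Gaussian field on $\mathbb R^d$ with covariance $1/12-D(\|x-y\|^2)$. Its increments have variance at most $\|x-y\|$. Dudley's entropy bound therefore gives
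$$
E\sup_{\|y\|\le t}|H(y)|\lesssim1+\sqrt{dt},\qquad
E\sup_{\substack{\|x\|,\|y\|\le t\\ \|x-y\|\le\epsilon}}|H(x)-H(y)|\lesssim\sqrt{d\epsilon\log(2+t/\epsilon)}.\tag{6.5}
$$

The link between isotropic fields and spherical spin glasses is known; see [13]. We use the following form of Theorem 1 of Chen and Sen [6]; see also [15].

*Let $\mathcal C$ be a power series with nonnegative coefficients and $\mathcal C(2)<\infty$. For the centered Gaussian process on the unit sphere of $\mathbb R^d$ with covariance $\mathcal C(x'y)$, the expected maximum divided by $\sqrt d$ converges to*
$$
\inf_\varphi\ \frac12\Bigl\{\mathcal C'(0)\varphi(0)+\int_0^1\Bigl(\mathcal C''\varphi+\frac1\varphi\Bigr)\Bigr\},\tag{6.6}
$$
*where $\varphi$ ranges over positive, continuous, concave, nonincreasing functions on $[0,1]$.*

In the notation of [6], $\varphi(t)=L-\int_0^t\alpha$. The constant term of $\mathcal C$ is irrelevant. By rotational invariance, its linear term acts as an external field with $h^2=\mathcal C'(0)$.

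For $Q>0$ and concave nondecreasing $\chi:(0,Q]\to(0,\infty)$, put
$$
\mathcal P(D,\chi)=\frac12\Bigl\{D'(Q)\chi(Q)+\int_0^Q\Bigl(-D''\chi+\frac1\chi\Bigr)\Bigr\},\qquad G(Q)=\inf_\chi\mathcal P(D,\chi).
$$

**Lemma 6.2.** *As $d\to\infty$, $d^{-1/2}E\max_{\|y\|^2=Q/2}H(y)\to G(Q)$. The function $G^2$ is concave, and $G(Q)^2\lesssim\sqrt Q$.*

*Proof.* Let $D_K$ consist of the first $K$ terms of $D$, and let $H_K$ be the corresponding part of $H$. Formula (6.6) applies to $\mathcal C(t)=D_K(\infty)-D_K(Q(1-t))$. The substitution $\chi(q)=Q\varphi(1-q/Q)$ turns it into $\inf_\chi\mathcal P(D_K,\chi)$. Allowing $\chi(0+)=0$ does not change this infimum, as one sees by adding a small constant to $\chi$.

The increments of $H-H_K$ have variance at most $\min(\|x-y\|,1/K)$. By Dudley's bound, its expected maximum divided by $\sqrt d$ tends to zero as $K\to\infty$, uniformly in $d$.

Using the trial function $\min(\chi,\lambda q^{3/4})$, we also have
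$$
0\le G(Q)-\inf_\chi\mathcal P(D_K,\chi)\le\mathcal P(D-D_K,\lambda q^{3/4}).
$$
Since $c(q)\lesssim q^{-3/2}$, the right side vanishes as $K\to\infty$ and then $\lambda\to\infty$. This proves the limit. The choice $\chi=q^{3/4}$ gives the bound on $G$.

If $\mathcal P(D,\chi)<\infty$, then $\chi(0+)=0$, so $\chi(q)=\int\min(q,Qx)\,\varpi(dx)$ for a measure $\varpi$ on $(0,1]$. Optimizing over multiples of $\chi$ gives
$$
G(Q)^2=\inf_\varpi\ \int D(Qx)\,\varpi(dx)\cdot\int_0^1\frac{dy}{\int\min(y,x)\,\varpi(dx)}.
$$
This is an infimum of concave functions of $Q$. ∎

For $\mu,\nu>0$, define
$$
V(\mu,\nu)=\sup_{Q>0}\frac{G(Q)^2}{\mu Q+\nu/6},\qquad V_*=V(1,1).
$$

**Lemma 6.3.** *Equation (3.1) has a unique solution, and $q_*<1/18$. The supremum defining $V_*$ is attained at a unique point $Q_*$. The function $V$ is differentiable at $(1,1)$, where*
$$
-2\partial_\mu V=\kappa-1,\qquad-24\,\partial_\nu V=w_*^2 .
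$$
*Moreover,*
$$
V_*=w_*G(Q_*)-w_*^2\Bigl(\frac{Q_*}4+\frac1{24}\Bigr)=\frac12\Bigl(\kappa-1+\frac{w_*^2}{12}\Bigr)>\frac1{12}.\tag{6.7}
$$

*Proof.* We first show that $c^{-1/2}$ is concave on $(0,1/18]$. For $z\ge9$, the series in (4.1) gives
$$
\Theta\ge0.99,\qquad0<\Theta'\le4ze^{-z},\qquad-\Theta''\le4ze^{-z}.
$$
With $h=\Theta^{-1/2}$, the second derivative of $c^{-1/2}$ has the sign of $z^2h''+\frac12zh'-\frac3{16}h$. Here $h'<0$, and
$$
\frac{z^2h''}h\le\frac34\Bigl(\frac{4z^2e^{-z}}{0.99}\Bigr)^2+\frac{2z^3e^{-z}}{0.99}<0.184<\frac3{16}.
$$
This proves the concavity.

Next let $\Xi(q)=(q+1/6)\sqrt{c(q)}-\int_0^q\sqrt c$. This function is strictly decreasing, and $\Xi(0+)=\infty$. On $(0,1/18]$ the function $q^{3/4}\sqrt{c(q)}$ is strictly decreasing, so $\int_0^q\sqrt c>4q\sqrt{c(q)}$ there. Hence $\Xi(1/18)<0$, which proves the assertions on $q_*$.

For $q<1/18$, put $Q=q+D'(q)/c(q)$. Then $dQ/dq=-D'c'/c^2>0$. The function $\chi_q(p)=c(\min(p,q))^{-1/2}$ is concave and nondecreasing; it has the form of the minimizer in [6, Proposition 2]. For any competitor $\chi$, we use $1/\chi\ge2/\chi_q-\chi/\chi_q^2$ and $\chi\le\chi(Q)$ to get
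$$
\mathcal P(D,\chi)\ge\int_0^Q\frac1{\chi_q}+\frac{\chi(Q)}2\Bigl\{D'(Q)+\int_q^Q\bigl(c(p)-c(q)\bigr)dp\Bigr\}=\int_0^Q\frac1{\chi_q}.
$$
Equality holds for $\chi=\chi_q$. Therefore
$$
G(Q)=\int_0^q\sqrt c+(Q-q)\sqrt{c(q)},\qquad G'(Q)=\tfrac12\sqrt{c(q)}.
$$

The derivative of $G(Q)^2/(Q+1/6)$ thus has the sign of $\Xi(q)$. So this ratio has a strict local maximum at $Q_*=q_*+D'(q_*)/c(q_*)$. Its upper level sets are intervals, because $G^2$ is concave. Hence $Q_*$ is the unique global maximizer, and $G(Q_*)=(Q_*+1/6)\sqrt{c(q_*)}$.

For $(\mu,\nu)$ near $(1,1)$, the bound $G^2\lesssim\sqrt Q$ confines the maximizers to a compact subset of $(0,\infty)$. The envelope theorem now gives differentiability, with
$$
V_*=(Q_*+\tfrac16)c(q_*),\qquad-\partial_\mu V=Q_*c(q_*),\qquad-\partial_\nu V=\tfrac16c(q_*).
$$
The stated identities follow from $1+2Q_*c(q_*)=\kappa$ and $4c(q_*)=w_*^2$. Finally, $\kappa\ge\vartheta(q_*)\ge(2\pi q_*)^{-1/2}>3/\sqrt\pi$, which gives $V_*>1/12$. ∎

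Let $W\sim N(0,I_d)$ be independent of $H$. For $w=0$ we read $wH(x/w)$ as zero.

**Lemma 6.4.** *For $\alpha,\mu,\nu>0$ and $0\le\epsilon<1$,*
$$
\limsup_{d\to\infty}\,\sup_{w\ge0}\,E\sup_x\Bigl\{\frac{\sqrt{1-\epsilon}\,wH(x/w)+\alpha W'x}{\sqrt d}-\frac\mu2\|x\|^2-\frac{\nu w^2}{24}\Bigr\}\le\frac{\alpha^2}{2\mu}+(1-\epsilon)V(\mu,\nu).
$$

*Proof.* Complete the square in $x$. By stationarity and independence, shifting $x$ by $\alpha W/(\mu\sqrt d)$ does not change the law of the field, and the term that splits off has mean $\alpha^2/(2\mu)$. Write the shifted variable as $wy$ and maximize over $w$. What remains is at most $(1-\epsilon)E\mathcal M^2$, where
$$
\mathcal M=\sup_y\frac{H(y)_+}{\{d(2\mu\|y\|^2+\nu/6)\}^{1/2}}.
$$
By (6.5) and a sum over dyadic shells, the region $\|y\|>t$ contributes $O(t^{-1/2})$ to $E\mathcal M$. The second bound in (6.5) reduces the region $\|y\|\le t$ to finitely many spheres, with arbitrarily small error.

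By Gaussian concentration, $\mathcal M$ and the normalized maxima over these spheres have variance $O(1/d)$. Lemma 6.2 then gives $E\mathcal M^2\to V(\mu,\nu)$. ∎

### 6.3. The log likelihood on a grid

We need a comparison lemma, which combines the interpolation arguments of [5] and [7].

**Lemma 6.5.** *Let $Y_1,\dots,Y_n$ be i.i.d. centered vectors in $\mathbb R^k$ with $\bar Y=\max_j|Y_{1j}|\le1$. Let $\mathcal G$ be a centered Gaussian vector, let $t\in\mathbb R^k$, and put*
$$
M_Y=\max_j\Bigl(\sum_iY_{ij}+t_j\Bigr),\qquad\gamma_{jl}=nE(Y_{1j}-Y_{1l})^2-E(\mathcal G_j-\mathcal G_l)^2 .
$$
*For $\lambda>0$ and either choice of sign,*
$$
\pm\bigl\{EM_Y-E\max_j(\mathcal G_j+t_j)\bigr\}\le\frac{\log k}\lambda+\lambda\max_{j,l}(\pm\gamma_{jl})+C\lambda^2nE\bar Y^3 .
$$
*Also $Ee^{\theta(M_Y-EM_Y)}\le\exp(C\theta^2nE\bar Y^2)$ for $|\theta|\le1$. Here $C$ is an absolute constant.*

*Proof.* The function $f(x)=\lambda^{-1}\log\sum_je^{\lambda(x_j+t_j)}$ is within $\lambda^{-1}\log k$ of the maximum. Its Hessian is $\lambda(\operatorname{diag}p-pp')$ for a probability vector $p$. The absolute values of its third derivatives sum to at most $6\lambda^2$.

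Take $\mathcal G$ independent of the $Y_i$, and differentiate $Ef(\sqrt v\sum_iY_i+\sqrt{1-v}\,\mathcal G)$ in $v$. Use Gaussian integration by parts for $\mathcal G$. For each $Y_i$, use a Taylor expansion around the sum with $Y_i$ removed, and then restore $Y_i$ in the Hessian. The derivative equals
$$
\frac\lambda4E\sum_{j,l}p_jp_l\gamma_{jl}+O(\lambda^2nE\bar Y^3).
$$
Integrating over $v\in(0,1)$ gives the first claim.

The $i$th Doob martingale difference of $M_Y$ is bounded in absolute value by $\max_j|Y_{ij}|+E\bar Y\le2$. This gives the second claim. ∎

**Notation.** Put $M=2\sqrt{\log n}$ and $L=\exp\{(\log n)^{2/3}\}$. We write $O^*(x)$ for a quantity bounded by $L^Cx$ for large $n$, with a uniform constant $C$. By (A1), $O^*(\sigma^\gamma)\to0$ for each $\gamma>0$, and
$$
1/\sigma\lesssim d\,n^{-3\eta/2}.\tag{6.8}
$$

Let $m=\phi F_0(1-F_0)$ and $\rho_0=\sqrt m\,\Lambda_0'$. Then $\|\rho_0\|^2=J$ and $\|\rho_0'\|<\infty$. For large $n$, the functions $|\Lambda_0|$, $\Lambda_0'$, $|\Lambda_0''|$ and $|m'/m|$ are at most $L/2$ on $[-M,M]$.

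Let $B^+$ be the $1/L$-neighborhood of $B$. The definition of $B$ gives $B\subset[-M/2,M/2]$ and
$$
m\gtrsim\sigma^{3/2}\text{ on }B^+,\qquad m\lesssim\sigma^{3/2}\text{ within }1/L\text{ of }u_\pm,\qquad\int_{B^c}(m+\rho_0^2)=O^*(\sigma^{3/2}).\tag{6.9}
$$

Write $A(x)=\log(1+e^x)$, $\ell(\Delta,x)=\Delta x-A(x)$ and $\varsigma_i=2\Delta_i-1$. For $b\in\mathbb R^d$ and a nondecreasing function $\Lambda$, which we call a link, put
$$
\mathcal L_n(b,\Lambda)=\sum_{i=1}^n\bigl\{\ell(\Delta_i,\Lambda(U_i+b'Z_i))-\ell(\Delta_i,\Lambda_0(U_i))\bigr\}.
$$

**Admissible links.** A link is *admissible* if $|\Lambda|\le L$ and
$$
\int_{|u|\le M-1}m\,\min\{(\Lambda-\Lambda_0)^2,1\}\le L^3\sigma^2.\tag{6.10}
$$
Suppose that $|\Lambda-\Lambda_0|\ge h$ at a point of $B^+$, where $h\le1$. By monotonicity, $|\Lambda-\Lambda_0|\ge h/2$ on an adjacent interval of length $h/L$. Thus (6.9) and (6.10) give
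$$
\sup_{B^+}|\Lambda-\Lambda_0|=O^*(\sigma^{1/6}).\tag{6.11}
$$

For an admissible link, define
$$
s_\Lambda(u)=\sqrt{m(u)}\,\{\Lambda(u)-\Lambda_0(u)\}\,\bigl(1-\sigma^{-1/2}\operatorname{dist}(u,B)\bigr)_+ .
$$
Then $\|s_\Lambda\|=O^*(\sigma)$. Since $d\Lambda\ge0$, the bounds (6.9) and (6.11) give $ds_\Lambda\ge-(\rho_0+\sigma^{1/7})\,du$.

Let $\rho(u)=\{\rho_0(u)+\sigma^{1/7}\}\min\{1,(M-|u|)_+\}$. Then $\|\rho\|^2\le J+O^*(\sigma^{1/7})$ and $\|\rho'\|=O(1)$. Hence Lemma 6.1 applies to $s_\Lambda$ with $\Gamma=J+\sigma^{1/8}$. We denote its quantities $w$ and $\delta$ by $\sigma w_\Lambda$ and $\delta_\Lambda$, both taken as zero if $s_\Lambda=0$. Note that $w_\Lambda=O^*(1)$.

Let $\mathcal B=\{b\in n^{-4}\mathbb Z^d:\|b\|\le L\sigma\}$, so that $\log|\mathcal B|\lesssim d\log n$.

**Proposition 6.6.** *(i) Let $\mathcal A$ be a deterministic set of at most $\exp(dn^{-\eta})$ admissible links. Fix $\alpha,\mu,\nu>0$ and $\epsilon\in[0,1)$. Uniformly over $b\in\mathcal B$ and $\Lambda\in\mathcal A$ with $c_1\delta_\Lambda\ge\epsilon$,*
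$$
\frac{\mathcal L_n(b,\Lambda)+(\alpha-1)b'S}d-\frac{\mu-1}2\,\frac{\|b\|^2}{\sigma^2}-\frac{\nu-1}{24}\,w_\Lambda^2\le\frac{\alpha^2+\epsilon/6}{2\mu}+(1-\epsilon)V(\mu,\nu)+o_p(1).
$$
*(ii) There is a deterministic link $\Lambda^\circ$ with $\max_{b\in\mathcal B}\mathcal L_n(b,\Lambda^\circ)/d\ge\frac12+V_*-o_p(1)$.*

*Proof.* *Step 1: truncating the index.* Let $\tau=L^5\sigma$, and let $\zeta_b$ be $b'Z$ truncated to $[-\tau,\tau]$. For $b\in\mathcal B$ we have $P(|b'Z|>\tau)\le2e^{-L^8/2}$. The probability that more than $d/L^6$ observations are truncated is therefore at most $e^{-dL^2/3}$. So w.h.p. this happens for no $b\in\mathcal B$. On that event, replacing $b'Z_i$ by $\zeta_{b,i}$ changes $\mathcal L_n$ by at most $2d/L^5$.

We may also replace $b'S$ by $\sum_i\xi_i\Lambda_0'(U_i)\zeta_{b,i}1_B(U_i)$, with a uniform error $o_p(d)$. Indeed, the part of $S$ with $U_i\notin B$ has expected squared norm $O^*(nd\sigma^{3/2})$, by (6.9). Moreover, $\sum_iZ_iZ_i'$ has norm at most $2n$ w.h.p. By the Cauchy–Schwarz inequality, the truncation therefore costs at most $L(d/L^6)^{1/2}(2n)^{1/2}L\sigma\lesssim d/L$.

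*Step 2: observations outside $B$.* By monotonicity, their contribution to the truncated log likelihood is, for every $b$, at most
$$
\sum_{U_i\notin B}\bigl\{\ell(\Delta_i,\Lambda(U_i+\varsigma_i\tau))-\ell(\Delta_i,\Lambda_0(U_i))\bigr\}.
$$
With $F=A'\circ\Lambda$, the exponential of this sum has expectation
$$
\Bigl[1+\int_{B^c}\phi(u)\{F(u+\tau)-F(u-\tau)\}\,du\Bigr]^n .
$$
The integral over $u>u_+$ is at most $2\tau\phi(u_+)\{1-F(u_+-\tau)\}$, which is $O(\tau\sigma^{3/2})$ by (6.11). The left tail is treated in the same way. The expectation is thus $\exp\{O^*(d\sigma^{1/2})\}$. By Markov's inequality, w.h.p. the sum is at most $d/L$ for all $\Lambda\in\mathcal A$.

*Step 3: second moments inside $B$.* Put
$$
g_b^\alpha(u,Z)=1_B(u)\bigl\{\Lambda(u+\zeta_b)-\Lambda_0(u)+(\alpha-1)\Lambda_0'(u)\zeta_b\bigr\},\qquad Y(b)=\xi\,g_b^\alpha(U,Z).
$$
In the norm $\{\int Ef(u,Z)^2du\}^{1/2}$, we claim that
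$$
\sqrt{m(u)}\,g_b^\alpha(u,Z)=s_\Lambda(u+b'Z)+\alpha\rho_0(u)\,b'Z+O^*(\sigma^{7/6}).\tag{6.12}
$$
There are four sources of error.

- Linearizing $\Lambda_0$ and replacing $m(u)$ by $m(u+\zeta_b)$ cost $O^*(\sigma^2)$.
- The cutoffs of $\Lambda-\Lambda_0$ differ only within $2\sigma^{1/2}$ of $u_\pm$. By (6.9) and (6.11), the squared cost is $O^*(\sigma^{1/2+3/2+1/3})$.
- Removing $1_B$ from the linear term costs $O^*(\sigma^{7/4})$, by (6.9).
- Replacing $\zeta_b$ by $b'Z$ costs less than any power of $1/n$.

The two main terms in (6.12) are nearly orthogonal. Since $EZ=0$, for $b,e\in\mathcal B$,
$$
\Bigl|E\int s_\Lambda(u+b'Z)\rho_0(u)\,e'Z\,du\Bigr|=\Bigl|E\int s_\Lambda(u)\{\rho_0(u-b'Z)-\rho_0(u)\}\,e'Z\,du\Bigr|.
$$
This is at most $\|s_\Lambda\|\,\|\rho_0'\|\,\|b\|\,\|e\|=O^*(\sigma^3)$. Consequently,
$$
nE\{Y(b)-Y(e)\}^2=2nD_{s_\Lambda}(\|b-e\|^2)+\frac{d\alpha^2\|b-e\|^2}{\sigma^2}+O^*(d\sigma^{1/6}),\tag{6.13}
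$$
$$
n\int m\,E(g_b^1)^2\,du=d\Bigl(\frac{w_\Lambda^2}{12}+\frac{\|b\|^2}{\sigma^2}\Bigr)+O^*(d\sigma^{1/8}).\tag{6.14}
$$

*Step 4: the drift.* An observation in $B$ contributes $\xi g_b^1-k_b$ to the truncated log likelihood, where
$$
k_b=A(\Lambda_0+g_b^1)-A(\Lambda_0)-F_0g_b^1=\tfrac12F_0(1-F_0)(g_b^1)^2\{1+O^*(\sigma^{1/6})\}.
$$
The variable $k_b$ is nonnegative, is bounded by $O^*(\sigma^{1/3})$, and has mean $O^*(\sigma^2)$. By Bernstein's inequality, its sum deviates from its expectation by more than $d/L$ with probability at most $2\exp(-d\sigma^{-1/3}L^{-C})$. Hence, by (6.14) and a union bound,
$$
\sum_ik_{b,i}=\frac d2\Bigl(\frac{w_\Lambda^2}{12}+\frac{\|b\|^2}{\sigma^2}\Bigr)+o_p(d)
$$
uniformly on $\mathcal B\times\mathcal A$. The left side of (i) is therefore at most $M_\Lambda/d+o_p(1)$, where
$$
M_\Lambda=\max_{b\in\mathcal B}\Bigl\{\sum_iY_i(b)-\frac{d\mu\|b\|^2}{2\sigma^2}-\frac{d\nu w_\Lambda^2}{24}\Bigr\}.
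$$

*Step 5: Gaussian comparison.* We have $\Lambda(U-\tau)\le\Lambda(U+\zeta_b)\le\Lambda(U+\tau)$. By (6.10) and (6.11), the envelope $\bar Y=\max_b|Y(b)|$ therefore satisfies $\bar Y=O^*(\sigma^{1/6})$ and $nE\bar Y^2=O^*(d)$.

For $x=b/\sigma$, let
$$
\mathcal G(b)=\sqrt d\,\Bigl\{\sqrt{1-\epsilon}\,w_\Lambda H(x/w_\Lambda)+\sqrt{\alpha^2+\epsilon/6}\;W'x\Bigr\}.
$$
If $c_1\delta_\Lambda\ge\epsilon$, then (6.1) shows that (6.13) is at most $E\{\mathcal G(b)-\mathcal G(e)\}^2+O^*(d\sigma^{1/8})$. Apply Lemma 6.5 with $\lambda=L$; all three error terms are $o(d)$. Lemma 6.4 then gives, uniformly in $\Lambda$,
$$
\frac{EM_\Lambda}d\le\frac{\alpha^2+\epsilon/6}{2\mu}+(1-\epsilon)V(\mu,\nu)+o(1).
$$
The last claim of Lemma 6.5 gives $P(|M_\Lambda-EM_\Lambda|>d/L)\le2\exp(-dL^{-C})$. A union bound over $\mathcal A$ proves (i).

*Step 6: the lower bound.* Take $\alpha=\mu=\nu=1$ and $\epsilon=0$. Let $[t]$ be the integer nearest to $t$, and let $\Lambda^\circ(u)$ be $\Lambda_0(w_*\sigma[u/(w_*\sigma)])$, truncated to $[-L,L]$. This link is admissible.

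W.h.p. all $|U_i|\le M-2$. An observation outside $B$ then contributes at least $-O^*(\sigma)|\xi_i|$ to the truncated log likelihood. Since $E|\xi|1_{B^c}(U)=2\int_{B^c}m$, these observations contribute at least $-o_p(d)$ in total. By Steps 1 and 4 and the concentration in Step 5, it remains to bound $EM_{\Lambda^\circ}$ from below.

In $L_2$, with $t=u/(w_*\sigma)$, we have $s_{\Lambda^\circ}(u)=w_*\sigma\rho_0(u)([t]-t)+O^*(\sigma^{7/4})$. Since $\rho_0'\in L_2$, averaging over periods gives
$$
\int s_{\Lambda^\circ}(u)\,s_{\Lambda^\circ}(u+xw_*\sigma)\,du=J\sigma^2w_*^2\sum_{k\ge1}\frac{\cos2\pi kx}{2\pi^2k^2}+O^*\bigl(\sigma^{11/4}(1+|x|)\bigr).
$$
Thus $w_{\Lambda^\circ}\to w_*$. Also, (6.13) agrees up to $O^*(d\sigma^{1/6})$ with the increment variance of $\mathcal G$ formed with $w_*$. Lemma 6.5 therefore applies with both signs.

In the Gaussian problem, choose $x$ to maximize $H(x/w_*)$ on the sphere with center $W/\sqrt d$ and squared radius $w_*^2Q_*/2$. If $\|W\|\le2\sqrt d$, round $x$ to $\mathcal B/\sigma$, at a cost that is negligible by (6.5). On the exponentially unlikely complement, take $x=0$. Lemma 6.2 and (6.7) give
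$$
\liminf\frac{EM_{\Lambda^\circ}}d\ge\frac12+w_*G(Q_*)-w_*^2\Bigl(\frac{Q_*}4+\frac1{24}\Bigr)=\frac12+V_* .\qquad∎
$$

### 6.4. Proof of Theorems 3.1 and 3.2

We first maximize the likelihood over all distribution functions and all indices $\theta U+b'Z$, normalized by $\max(|\theta|,\|b\|)=1$. Let $\hat l\ge0$ be the maximum minus $l_n(\beta_0,F_0)$. Let $(\hat\theta,\hat b,\hat\Lambda)$ be a maximizer, where $\hat\Lambda$ is the logit of the distribution function. Parts 1–3 hold uniformly over all maximizers.

*Part 1 (Rounding).* Round the values of $\hat\Lambda$ to the nearest point of $(\sigma/L)\mathbb Z\cap[-L,L]$. On each level set of an isotonic MLE, the fitted probability is the average of the $\Delta_i$. The loss in log likelihood is therefore a sum of Bernoulli Kullback–Leibler divergences. It is at most $n(\sigma^2/L^2+e^{1-L})=o(d)$.

Next move each jump to the nearest point of $n^{-3}\mathbb Z\cap[-n,n]$, and round $(\hat\theta,\hat b)$ to $n^{-4}\mathbb Z^{d+1}$. Call the result $(\theta,b,\Lambda)$, with $\Lambda$ right-continuous. The link $\Lambda$ lies in a deterministic set $\mathcal A_0$ with $\log|\mathcal A_0|=O^*(1/\sigma)\le dn^{-\eta}$, by (6.8). There are $\exp\{O(d\log n)\}$ possible triples.

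W.h.p. all $\|(U_i,Z_i)\|\le\sqrt n$, so each index moves by at most $n^{-3}$. Monotonicity then gives $\hat l\le\bar{\mathcal L}(\theta,b,\Lambda)+o(d)$, where
$$
\bar{\mathcal L}(\theta,b,\Lambda)=\sum_i\bigl\{\ell(\Delta_i,\Lambda(\theta U_i+b'Z_i+\varsigma_in^{-2}))-\ell(\Delta_i,\Lambda_0(U_i))\bigr\}.
$$

*Part 2 (Localization).* For a fixed triple, let $F=A'(\Lambda(\theta U+b'Z))$. Let $1-h^2$ be the Hellinger affinity between the model with success probability $F$ and the true model. The shift by $\varsigma n^{-2}$ adds mass $O(n^{-2})$ to the density, so
$$
Ee^{\bar{\mathcal L}/2}\le(1-h^2+C/n)^n.
$$
The rounded MLE has $\bar{\mathcal L}\ge-d$ w.h.p. By Markov's inequality and a union bound, it satisfies $h^2\lesssim\sigma^2\log n$ w.h.p.

By Gaussian symmetry and monotonicity, $E[(U,Z)F]$ is a nonnegative multiple of $(\theta,b)$. It lies within $\sqrt2\,h$ of $E[(U,Z)F_0(U)]=(Ef_0(U),0)$. Hence $\theta>0$ and $\|b\|/\theta\lesssim h$. The normalization now forces $\hat\theta=\theta=1$, and $b\in\mathcal B$.

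The squared Hellinger distance between Bernoulli laws with logits $x$ and $y$ is at least a constant times $A''(y)\min\{(x-y)^2,1\}$. Since $P(|b'Z|\le\|b\|)>1/2$, there is a number $\zeta$ with $|\zeta|\le\|b\|$ and
$$
\int m(u)\min\bigl\{(\Lambda(u+\zeta)-\Lambda_0(u))^2,1\bigr\}\,du\lesssim h^2 .
$$
The bounds on $\Lambda_0'$ and $m'/m$ then give (6.10). So $\Lambda$ belongs to the set $\mathcal A$ of admissible members of $\mathcal A_0$.

*Part 3 (Identification of the limits).* Put $U_i^*=U_i+\varsigma_in^{-2}$. The functions $\phi F_0$ and $\phi(1-F_0)$ have bounded variation. The sample $(U_i^*,Z_i,\Delta_i)_{i\le n}$ is therefore within total variation distance $O(1/n)$ of the original sample, and Proposition 6.6(i) applies to it.

Its statistics satisfy $\mathcal L_n^*(b,\Lambda)=\bar{\mathcal L}(1,b,\Lambda)+o_p(1)$ and $\|S^*-S\|=o_p(1)$. Applying Proposition 6.6(ii) to the original sample, we get
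$$
\tfrac12+V_*-o_p(1)\le\frac{\hat l}d\le\frac{\mathcal L_n^*(b,\Lambda)}d+o_p(1)\le\tfrac12+V_*+o_p(1).\tag{6.15}
$$

Subtract (6.15) from Proposition 6.6(i), with $\epsilon=0$, varying one parameter at a time. Up to $o_p(1)$,
$$
\begin{aligned}
(\alpha-1)\,\frac{b'S}d&\le\frac{\alpha^2-1}2,\\
-\frac{\mu-1}2\,\frac{\|b\|^2}{\sigma^2}&\le\frac1{2\mu}-\frac12+V(\mu,1)-V_*,\\
-\frac{\nu-1}{24}\,w_\Lambda^2&\le V(1,\nu)-V_* .
\end{aligned}
$$
Let each parameter tend to one from both sides. Lemma 6.3 and $\|\hat b-b\|\le n^{-3}$ give
$$
\frac{\hat b'S}d\xrightarrow{p}1,\qquad\frac{\|\hat b\|^2}{\sigma^2}\xrightarrow{p}\kappa,\qquad w_\Lambda\xrightarrow{p}w_* .\tag{6.16}
$$
For $\alpha=\mu=\nu=1$ and $\epsilon>0$, the bound in Proposition 6.6(i) is $\frac12+V_*-\epsilon(V_*-\frac1{12})$. Together with (6.7) and (6.15), this shows that $\delta_\Lambda\xrightarrow{p}0$.

*Part 4 (Proof of Theorem 3.1).* The coefficient of $T$ in $U+\hat b'Z$ is $1+a'\Sigma^{-1/2}\hat b$, which tends to one in probability. So w.h.p. the maximizing indices are exactly those of Section 2, and
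$$
T-\hat\beta_n'X=\hat t\,(U+\hat b'Z),\qquad\hat\beta_n-\beta_0=\hat t\,\Sigma^{-1/2}\hat b,\qquad\hat t=(1+a'\Sigma^{-1/2}\hat b)^{-1}.
$$
The expression in (i) equals $\hat t^2\|\hat b\|^2/\sigma^2$, so (i) follows from (6.16).

Put $\tilde b=S/(nJ)$. Conditioning on the $(U_i,\Delta_i)$ shows that $\|\tilde b\|^2/\sigma^2\xrightarrow{p}1$. By (6.16), the Gram matrix of $\tilde b/\sigma$ and $(\hat b-\tilde b)/\sigma$ tends in probability to $\operatorname{diag}(1,\kappa-1)$.

Apply the selection rule of Section 2 to the cone of all maximizing indices; w.h.p. this changes nothing. The rule commutes with a common rotation of the $Z_i$, so the law of $(\hat b,\tilde b)$ is rotation invariant. The inner products of these vectors with a fixed unit vector therefore have the same joint law as their inner products with $W/\|W\|$, for an independent $W\sim N(0,I_d)$.

Take the unit vector proportional to $\Sigma^{-1/2}v_n$. Since $\sqrt d/\sigma=\sqrt{nJ}$ and $v_n'\mathcal I^{-1}v_n=\|\Sigma^{-1/2}v_n\|^2/J$, part (ii) follows. The same argument gives $\hat t=1+O_p(n^{-1/2})$.

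*Part 5 (Proof of Theorem 3.2).* The rounding in Part 1 also applies to the MLE of $F$ at $\beta_0$. For each $\Lambda\in\mathcal A_0$ we have $E\exp\bar{\mathcal L}(1,0,\Lambda)=O(1)$. A union bound gives
$$
0\le\max_Fl_n(\beta_0,F)-l_n(\beta_0,F_0)=o_p(d).
$$
Part (i) now follows from (6.15) and (6.7).

For (ii), let $\Lambda$ again be the rounded link of the full MLE. We have $\hat F_n(u)=A'(\hat\Lambda(u/\hat t))$, and $|u/\hat t-u|=o_p(\sigma/L^2)$ uniformly on $B$. Near $B$, the functions $\hat\Lambda$ and $\Lambda$ differ by at most $\sigma/L$, except on a set of measure $O^*(n^{-3}/\sigma)$. On that set, monotonicity and (6.11) bound the difference by $O^*(\sigma^{1/6})$. Expanding $A'$ and treating the endpoints of $B$ as in (6.12), we obtain
$$
\|r_n-s_\Lambda(\cdot/\hat t)\|=o_p(\sigma).\tag{6.17}
$$

Let $\varpi_n$ be the symmetric spectral measure defined by
$$
\int e^{ix\omega}\,\varpi_n(d\omega)=\frac1{\Gamma\sigma^2w_\Lambda^2}\int s_\Lambda(u)\,s_\Lambda(u+xw_\Lambda\sigma)\,du .
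$$
By the definition of $\delta_\Lambda$, the integral $\int e^{-q\omega^2/2}\varpi_n(d\omega)$ is within $\delta_\Lambda=o_p(1)$ of $1/12-D(q)$ for all $q\ge0$. The continuity theorem for Laplace transforms shows that $\varpi_n$ converges weakly, in probability, to the measure with mass $1/(4\pi^2k^2)$ at $2\pi k$ for each integer $k\ne0$.

The Fourier transforms therefore converge, locally uniformly in $x$, to
$$
\sum_{k\ge1}\frac{\cos2\pi kx}{2\pi^2k^2}=\frac1{12}-\frac{\bar x(1-\bar x)}2 .
$$
Together with (6.16), (6.17) and $n\Gamma\sigma^2/d\to1$, this proves (ii). ∎

## References

[1] Balabdaoui, F., Durot, C. and Jankowski, H. (2019). Least squares estimation in the monotone single index model. *Bernoulli* **25** 3276–3310.

[2] Balabdaoui, F. and Groeneboom, P. (2020). Profile least squares estimators in the monotone single index model. arXiv:2001.05454.

[3] Balabdaoui, F., Groeneboom, P. and Hendrickx, K. (2019). Score estimation in the monotone single-index model. *Scand. J. Stat.* **46** 517–544.

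[4] Carneiro, E., Littmann, F. and Vaaler, J. D. (2013). Gaussian subordination for the Beurling–Selberg extremal problem. *Trans. Amer. Math. Soc.* **365** 3493–3534.

[5] Chatterjee, S. (2005). An error bound in the Sudakov–Fernique inequality. arXiv:math/0510424.

[6] Chen, W.-K. and Sen, A. (2017). Parisi formula, disorder chaos and fluctuation for the ground state energy in the spherical mixed $p$-spin models. *Comm. Math. Phys.* **350** 129–173.

[7] Chernozhukov, V., Chetverikov, D. and Kato, K. (2013). Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. *Ann. Statist.* **41** 2786–2819.

[8] Cohn, H. and Kumar, A. (2007). Universally optimal distribution of points on spheres. *J. Amer. Math. Soc.* **20** 99–148.

[9] Cosslett, S. R. (1983). Distribution-free maximum likelihood estimator of the binary choice model. *Econometrica* **51** 765–782.

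[10] Cosslett, S. R. (1987). Efficiency bounds for distribution-free estimators of the binary choice and the censored regression models. *Econometrica* **55** 559–585.

[11] Dai, R., Song, H., Barber, R. F. and Raskutti, G. (2022). Convergence guarantee for the sparse monotone single index model. *Electron. J. Stat.* **16**. arXiv:2105.07587.

[12] Fan, Y., Han, F., Li, W. and Zhou, X.-H. (2020). On rank estimators in increasing dimensions. *J. Econometrics* **214** 379–412.

[13] Fyodorov, Y. V. and Sommers, H.-J. (2007). Classical particle in a box with random potential: exploiting rotational symmetry of replicated Hamiltonian. *Nuclear Phys. B* **764** 128–167.

[14] Groeneboom, P. and Hendrickx, K. (2018). Current status linear regression. *Ann. Statist.* **46** 1415–1444.

[15] Jagannath, A. and Tobasco, I. (2017). Low temperature asymptotics of spherical mean field spin glasses. *Comm. Math. Phys.* **352** 979–1017.

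[16] Khan, S., Lan, X., Tamer, E. and Yao, Q. Estimating high dimensional monotone index models by iterative convex optimization. arXiv:2110.04388.

[17] Klein, R. W. and Spady, R. H. (1993). An efficient semiparametric estimator for binary response models. *Econometrica* **61** 387–421.

[18] Montanari, A. and Zhou, K. (2026). Replica symmetry breaking and algorithmic thresholds in empirical risk minimization under multi-index model. arXiv:2606.28573.

[19] Mukherjee, D., Banerjee, M. and Ritov, Y. (2021). Optimal linear discriminators for the discrete choice model in growing dimensions. *Ann. Statist.* **49**. arXiv:1903.10063.

[20] Murphy, S. A., van der Vaart, A. W. and Wellner, J. A. (1999). Current status regression. *Math. Methods Statist.* **8** 407–425.

[21] Sawaya, K., Uematsu, Y. and Imaizumi, M. (2024). High-dimensional single-index models: link estimation and marginal inference. arXiv:2404.17812.

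[22] Sur, P. and Candès, E. J. (2019). A modern maximum-likelihood theory for high-dimensional logistic regression. *Proc. Natl. Acad. Sci. USA* **116** 14516–14525.
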